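\documentclass{amsart}
\usepackage{amssymb,enumitem,hyperref}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\hdim}{\dim_H}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\st}{st}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\e}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Spread-out Furstenberg sets in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an optimal $\delta$-discretized Furstenberg estimate for lines in $\R^3$ with spread-out shadings. Under the convex Wolff axioms, such shadings are essentially disjoint, however sparse they are and however they vary from line to line. As a corollary, if $E\subset\R^3$ contains an Ahlfors $s$-regular subset of a line in every direction, with $s>0$, then
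\[ \hdim E\ge 2+s. \]
This is sharp. It is the three-dimensional counterpart of the planar theorem of Orponen--Shmerkin and Cohen--Shmerkin--Wang--Zakharov. The case $s=1$ contains the Kakeya theorem of Wang and Zahl, of which we obtain a new proof.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Orponen and Shmerkin \cite{OS} recently introduced spread-out sets. Their work, together with that of Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}, shows that spread-out subsets of lines in the plane overlap no more than full segments do, up to $\delta^{-\eta}$ factors. This is a fractal strengthening of the planar Kakeya theorem. Here we prove the same strengthening of the Kakeya theorem in $\R^3$. The main result is the discretized Theorem \ref{thm:main}. We begin with its consequence for Hausdorff dimension.

\subsection{Fractal Kakeya sets}

Wang and Zahl \cite{WZ} proved that a set in $\R^3$ containing a segment in every direction has dimension $3$; see also \cite{GWZ}. The Kakeya maximal estimate in $\R^3$ was then obtained in \cite{OAI}, and a proof of local smoothing, which implies the Kakeya conjecture in every dimension, has since been announced (see \cite{XW}).

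Suppose that $E\subset\R^3$ only contains an $s$-dimensional subset of a line in every direction. The maximal estimate gives $\hdim E\ge3s$. The expected sharp bound is $1+2s$, an exponent which comes from a lattice example \cite{Wo,Zh}. The planar analog of this exponent is $(1+3s)/2$, proved by Ren and Wang \cite{RW}. In the plane, the bound improves to $1+s$ when the subsets carry uniformly perfect measures \cite[Theorem 1.3]{CSWZ}. The higher-dimensional theorems of \cite{OS,CSWZ} concern the dual problem, with shadings unconcentrated near pencils, and do not cover subsets of lines in $\R^3$.

A measure $\nu$ on a line is \emph{$s$-Frostman} if $\nu(B(x,r))\lesssim r^s$. It is \emph{uniformly perfect} if its support has more than one point and, for some $D>1>\kappa$, we have $\nu(B(x,r))\le\kappa\,\nu(B(x,Dr))$ unless $\spt\nu\subset B(x,Dr)$. Ahlfors $s$-regular measures with $s>0$ have both properties.

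\begin{theorem}\label{thm:hausdorff}
Let $s\in(0,1]$, $E\subset\R^3$ and $\varnothing\ne\Omega\subset S^2$. Assume that for each $e\in\Omega$ some line with direction $e$ carries a uniformly perfect $s$-Frostman measure whose support lies in $E$. Then
\[ \hdim E\ge\hdim\Omega+s. \]
\end{theorem}

For instance, a set containing a bi-Lipschitz copy of the ternary Cantor set on a line in every direction has dimension at least $2+\log2/\log3$. Unions of concentric spheres show that the bound $2+s$ is sharp.

\subsection{Discretized formulation}

Let $\delta=2^{-n}$. We identify $L=(U,V)\in\R^2\times\R^2$ with the line $\{(t,L(t)):t\in\R\}$, where $L(t)=U+tV$, and we call $V$ its \emph{velocity}.

\begin{definition}[Spread-out measures and sets \cite{OS}]
A dyadic scale $r\in[\delta,1]$ is \emph{$\beta$-singular} for a point $t$ of a set $\Theta\subset\R$ if $\Theta\cap B(t,r)$ lies in an open interval of length $2\beta r$. A measure $\nu$ on $\R$ is \emph{$(\delta,\beta,C)$-spread-out} if $\nu(\Theta)\le C2^{-\beta\mathfrak s}$ for every Borel set $\Theta\subset\spt\nu$ all of whose points have at least $\mathfrak s$ such scales. A finite subset of $\delta\Z$ is spread-out if its uniform probability measure is.
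\end{definition}

For sets, this matches the definition in \cite{OS} up to constants, by \cite[Lemma 2.10]{OS}.

\begin{definition}[Convex Wolff axioms]
A set $\LL\subset\delta\Z^4\cap[-1,1]^4$ is \emph{$K$-Wolff} if
\[ |\LL\cap((U+E)\times(V+E))|\le K\delta^{-2}\operatorname{area}(E) \]
for all $U,V\in\R^2$ and all rectangles $E\subset\R^2$ with both sides at least $\delta$.
\end{definition}

Lines with $\delta$-separated velocities form an $O(1)$-Wolff set.

\begin{theorem}\label{thm:main}
For all $\beta,\eta_0\in(0,\frac12)$ there is $\e>0$ such that the following holds for all sufficiently small dyadic $\delta$. Let $\LL$ be $K$-Wolff. For each $L\in\LL$, let $\Theta(L)\subset\delta\Z\cap[0,1)$ be $(\delta,\beta,\delta^{-\e})$-spread-out. Then $\mathcal F=\{(t,L(t)):L\in\LL,\ t\in\Theta(L)\}$ satisfies
\[ |\mathcal F|_\delta\ge\delta^{\eta_0}K^{-1}\sum_{L\in\LL}|\Theta(L)|. \]
\end{theorem}

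\begin{remark}
Subsets of $\delta\Z\cap[0,1)$ of density at least $\delta^{\e/2}$ are admissible shadings, for an absolute $\beta$. Thus Theorem \ref{thm:main} contains the Wang--Zahl estimate. Estimates in terms of density alone must lose a power of the density, which may here be as small as $\delta^{1-s}$ for any $s>0$. Our proof gives no explicit value of $\e$, and we do not know the analogous result in $\R^4$.
\end{remark}

\subsection{Proof strategy and wider connections}

We use two external results: the $L^2$-flattening theorem for spread-out sets \cite{OS}, and Shmerkin's inverse theorem \cite{Sh}, which builds on Hochman's \cite{Ho}. No Kakeya estimate is assumed, and there is no reduction to a sticky case.

Take a typical incidence between a line $L$ and a point $p$. The lines through $p$ lie near a plane. Let $\delta^{c(\ell)}$ be the precision to which this plane stays constant along a segment of $L$ of length $\delta^\ell$. This defines a plank $P_\ell$ of dimensions $\delta^\ell\times\delta^\ell\times\delta^{\ell+c(\ell)}$, which can be recovered both from $p$ and from the segment. We show that the total volume of these planks, corrected for the sparseness of the shadings, does not decrease with $\ell$. There are three regimes.
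\begin{enumerate}[label=(\roman*)]
\item If $c$ jumps, then $L$ is the intersection of two transverse thin planks, so there are many planks.
\item If $c'=0$, then the lines through a rescaled plank are not coplanar, and flattening shows that they fill it.
\item If $0<c'<\infty$, then the plane twists. The set of heights of nearby sheets is then almost invariant under a dilate of the set of velocities. Spread-outness supplies dilations of almost every dyadic size, and the inverse theorem forces the heights to have full dimension.
\end{enumerate}

Planes of this kind go back to Katz, {\L}aba and Tao \cite{KLT}, and their twisting is central in the work of Wang and Zahl. Conditional entropies in two frames on one line, and the product of a time increment with a tilt increment, also appear in \cite{OAI}. Further sources of inspiration were the multi-parameter branching functions of \cite{CPZ}, the common information of \cite{GK}, and the high entropy method \cite{EK}.

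\subsection{Notation}

Logarithms are in base $2$. We write $|E|_\delta$ for the number of dyadic $\delta$-cubes meeting $E$, and $m_A$ for the uniform probability measure on $A$. \emph{Level $i$} means scale $2^{-i}$, and a \emph{block} is an interval of levels. The \emph{branching} of a set over the block $[i,i')$ is the largest number of level $i'$ cubes that it meets inside one level $i$ cube.

\section{Entropy and spread-out sets}

\subsection{Pseudofinite entropy}

Assume that Theorem \ref{thm:main} fails for some $\beta,\eta_0$, along a sequence with $\delta,\e\to0$. To avoid repeated pigeonholing, we use Hrushovski's coarse dimension \cite{Hr}. Take a non-principal ultrapower of the hereditarily finite sets over $\R$, with membership, arithmetic, logarithm and cardinality, and name the limits of $\delta,\LL,\Theta,K$ by constants. This structure is $\aleph_1$-saturated. Now $n$ is an infinite integer, and each $\Theta(L)$ is $(\delta,\beta,\delta^{-o(1)})$-spread-out. Exponents such as $\ell,c,\e$ will be standard reals.

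For a hyperfinite set $X$, let $\dim X=\st(n^{-1}\log|X|)$. For a tuple $z$ and a countable set $C$ of parameters, define
\[ h(z\mid C)=\inf\{\dim X: z\in X,\ X\text{ is $C$-definable}\} \]
and $I(z;z'\mid C)=h(z\mid C)-h(z\mid C,z')$. We use three standard facts; see \cite{Hr} or \cite[Section 2]{BB}.
\begin{enumerate}[label=(H\arabic*)]
\item $h(z\mid C)$ depends only on the type of $(z,C)$.
\item $h(z,z'\mid C)=h(z\mid C)+h(z'\mid C,z)$. Hence $h$ and $I$ obey the usual rules for Shannon entropy and mutual information.
\item Every nonempty $C$-definable $X$ contains some $z$ with $h(z\mid C)=\dim X$. Every $z$ has an \emph{independent copy} over $C$: an element $z'$ of the same type over $C$ with $I(z';D\mid C)=0$, where $D$ comprises all previously chosen parameters.
\end{enumerate}

We say that $C$ \emph{determines} $z$ if $h(z\mid C)=0$. Parameters of zero entropy, such as integers of size $O(n)$, affect no entropies, and we adjoin them freely. If each $C_{j+1}$ determines $C_j$, then
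\begin{equation}\label{telescope}
\sum_jI(Z;C_{j+1}\mid C_j)\le h(Z\mid C_0).
\end{equation}

We read $\delta^a$ as $2^{-\lfloor an\rfloor}$. Let $[z]_a$ be the result of rounding the coordinates of $z$ down to $\delta^a\Z$. Put $\val z=\st(\log|z|/\log\delta)$, and call $z$ \emph{bounded} if $\val z\ge0$. We say that $z=z'$ \emph{to precision $a$} if $\val(z-z')\ge a$. In that case $[z]_a$ and $[z']_a$ determine each other. For bounded $z\in\R^d$, the function $a\mapsto h([z]_a\mid C)$ is non-decreasing, $d$-Lipschitz, and zero at $0$. If $z'$ is an independent copy of $z$ over $C$, then
\begin{equation}\label{copy}
h([z]_a\mid C)>0\quad\Longrightarrow\quad\val(z-z')<a.
\end{equation}

\begin{lemma}\label{lem:energy}
Let $a,z\in\delta^\e\Z$ be bounded, and let $\eta>0$. Assume that $I(z;a\mid C)\le\eta$ and $I(z;a+z\mid C)\le\eta$. Then all sufficiently small $C$-definable sets $A\ni a$ and $B\ni z$ satisfy $\|m_A*m_B\|_2\ge\delta^{2\eta}\|m_A\|_2$.
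\end{lemma}
\begin{proof}
We have $h(a+z\mid C)\le h(a\mid C)+\eta$. Choose $A$, $B$ and $S\ni a+z$ whose dimensions are within $\eta/10$ of the respective entropies. The definable set $\{(a',z')\in A\times B:a'+z'\in S\}$ contains $(a,z)$. Hence $(m_A*m_B)(S)\ge\delta^{1.3\eta}$, while $|S|\le\delta^{-1.2\eta}|A|$. Apply Cauchy--Schwarz.
\end{proof}

\subsection{A generic incidence}

By (H3), fix $L\in\LL$ and $t\in\Theta(L)$ with $h(L,t)$ equal to the dimension of the set of all such pairs. By maximality, $h(t\mid L)=\dim\Theta(L)$. Write
\[ p=(t,[L(t)]_1),\qquad t_\ell=[t]_\ell,\qquad\tau_{\ell,\e}=\delta^{-\ell}(t_{\ell+\e}-t_\ell), \]
and $\Theta_\ell=\Theta(L)\cap[t_\ell,t_\ell+\delta^\ell)$. A parameter set is \emph{$\ell$-adapted} if it determines $t_\ell$ and is determined by $(L,t_\ell)$.

\begin{lemma}\label{lem:local}
Let $0\le\ell<\ell+\e\le1$.
\begin{enumerate}[label=\textup{(\roman*)}]
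\item If $C$ is $\ell$-adapted and $X\subset\Theta_\ell$ is a $(C,L)$-definable set containing $t$, then only $o(n)$ scales below $\delta^\ell$ are $\beta$-singular for $t$ in $X$.
\item The point $\tau_{\ell,\e}$ lies in a $(\delta^\e,\beta/4,\delta^{-o(1)})$-spread-out set of dimension $h(\tau_{\ell,\e}\mid L,t_\ell)$, definable from $(L,t_\ell)$ and parameters of zero entropy.
\end{enumerate}
\end{lemma}
\begin{proof}
We argue as in \cite[Lemma 2.8]{OS}. Fix $\eta>0$. Call a dyadic $\delta^\ell$-interval $J$ bad if, for some $\mathfrak s$, there is a subset of $\Theta(L)\cap J$ of relative size greater than $\delta^{-\eta}2^{-\beta\mathfrak s}$ whose points all have $\mathfrak s$ singular scales below $\delta^\ell$. Take the union of these subsets over the bad $J$ with a given $\mathfrak s$ and a given position modulo $3$. Spread-outness shows that the bad intervals contain a fraction at most $\delta^{\eta-o(1)}$ of $\Theta(L)$. Their union is $L$-definable, so it misses $t$. Thus the rescaled set $\Theta_\ell$ is spread-out with constant $\delta^{-o(1)}$. Genericity of $t$ also gives $h(t\mid L,t_\ell)=\dim\Theta_\ell$.

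For (i), the points of $X$ with at least as many singular scales as $t$ form a definable set containing $t$. It has dimension $\dim\Theta_\ell$, so this number of scales is $o(n)$.

For (ii), take the $\delta^{\ell+\e}$-intervals whose number of points of $\Theta_\ell$ lies in the same dyadic range as $|\Theta_{\ell+\e}|$. They carry a fraction $\delta^{o(1)}$ of $\Theta_\ell$, with comparable weights. Now apply the discretization lemma \cite[Lemma 2.10(i)]{OS}.
\end{proof}

\subsection{Flattening and the inverse theorem}

The next statement is \cite[Theorem 3.2]{OS} with $d=2$ and $k=1$.

\begin{theorem}\label{thm:flat}
For $\beta,\gamma\in(0,1)$ there is $\e_0>0$ such that the following holds for small dyadic $\Delta$. If $A,B\subset\Delta\Z\cap[-1,1]$ are nonempty, $|A|\le\Delta^{\gamma-1}$, and $B$ is $(\Delta,\beta,\Delta^{-\e_0})$-spread-out, then $\|m_A*m_B\|_2\le\Delta^{\e_0}\|m_A\|_2$.
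\end{theorem}

We quote the inverse theorem of \cite{Sh} in the form \cite[Theorem 3.4]{OS}.

\begin{theorem}\label{thm:inverse}
For $\zeta\in(0,1)$ and $T_0\ge1$ there are $T'\ge T_0$ and $\e_0>0$ such that the following holds for large multiples $m$ of $T'$. Let $A,B\subset2^{-m}\Z$ have diameter at most $1/4$, and assume $\|m_A*m_B\|_2\ge2^{-\e_0m}\|m_A\|_2$. Then there are nonempty $A_0\subset A$ and $B_0\subset B$, with $|B_0|\ge2^{-\zeta m}|B|$, which have the following properties after suitable translations. Over each block $[iT',(i+1)T')\subset[0,m)$, all intervals meeting $A_0$ have the same number $N_i$ of descendants meeting $A_0$. Moreover, either $N_i\ge2^{(1-\zeta)T'}$, or $B_0$ has branching $1$ over this block.
\end{theorem}

\begin{lemma}\label{lem:full}
For every $\gamma>0$ there is $\eta>0$ with the following property. Let $C$ be $\ell$-adapted, let $\tau=\tau_{\ell,\e}$, and let $a\in\delta^\e\Z$ be bounded. If
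\[ I(\tau;D,a\mid C)\le\eta\e\quad\text{and}\quad I(\tau;D,a+\tau\mid C)\le\eta\e, \]
then $h(a\mid C,D)\ge(1-\gamma)\e$.
\end{lemma}
\begin{proof}
Let $L^\dagger$ be an independent copy of $L$ over $(C,t_\ell,\tau)$, and put $C^\dagger=(C,t_\ell,D,L^\dagger)$. Both hypotheses remain true with $(\tau,L^\dagger)$ in place of the first $\tau$. By the chain rule, $I(\tau;a\mid C^\dagger)$ and $I(\tau;a+\tau\mid C^\dagger)$ are at most $\eta\e$, and $h(\tau\mid C^\dagger)\ge h(\tau\mid L,t_\ell)-\eta\e$.

Apply Lemma \ref{lem:energy}, taking $A$ inside a unit interval and $B$ inside the set that Lemma \ref{lem:local}(ii) provides for $L^\dagger$. Then $B$ has density at least $\delta^{2\eta\e}$ in that set, so it is $(\delta^\e,\beta/4,\delta^{-3\eta\e})$-spread-out. If $h(a\mid C^\dagger)<(1-\gamma)\e$ and $3\eta<\e_0$, this contradicts Theorem \ref{thm:flat}.
\end{proof}

\subsection{Branching profiles}\label{s:profiles}

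The material of this subsection is only needed in Section \ref{s:twist}. Let $\cV\subset\delta\Z^d$ be hyperfinite, let $z\in\cV$, and let $D_i(z)$ be the level $i$ cube containing $z$. Let $a^T_z(i)$ be the average of
\[ i'\longmapsto\log\frac{|\cV\cap D_{i'}(z)|}{|\cV\cap D_{i'+1}(z)|} \]
over the block $[jT,(j+1)T)$ containing $i$. The \emph{$T$-profile} of $z$ is $\psi^T_z=\min\{a_z^T,d\}$. Its sum over all levels is at most $\log|\cV|$.

Let $\mathcal I$ be a union of consecutive $T$-blocks, and let $E\subset\cV$ lie in one cube of the first level of $\mathcal I$. Then
\begin{equation}\label{kraft}
\log(\text{branching of $E$ over }\mathcal I)\le\max_{z\in E}\sum_{i\in\mathcal I}\psi_z^T(i)+|\mathcal I|/T.
\end{equation}
To see this, descend the dyadic tree at random, one block at a time. With probability $1/2$ follow the proportions of $\cV$, and otherwise choose a descendant uniformly. The cube of each $z\in E$ is reached with probability at least $2^{-\sum\psi^T_z-|\mathcal I|/T}$.

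There is a useful variant. Suppose that $\mathcal I$ is also divided into blocks of length $T'\ge T$, and that $E$ has branching at most $2^K$ over those blocks which lie outside some union $\cJ$ of them. Then the sum in \eqref{kraft} may be restricted to $\cJ$, at an additional cost $O((K+T)|\mathcal I|/T')$. Indeed, over the stretches not covered by $T$-blocks contained in $\cJ$, we descend uniformly among the cubes meeting $E$.

Let $V$ be the velocity of $L$, and put
\[ \mu(b)=h([V]_b\mid p). \]

\begin{lemma}\label{lem:profile}
For almost every $b\in(0,1)$ and every $\zeta>0$ there are a $p$-definable set $\cV\ni V$, a standard integer $T\ge1/\zeta$, and an internal function $g$ from levels to $[0,2]$ with the following properties. The function $g$ has zero entropy and is constant on blocks of some infinite length $T_\infty\le\sqrt n$. For every $\kappa>0$ and all sufficiently small $\rho>0$, each block $\mathcal I\subset[bn,(b+\rho)n]$ of length at least $\kappa\rho n$ satisfies
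\begin{equation}\label{profile}
\sum_{\mathcal I}|\psi_V^T-g|\le\zeta|\mathcal I|,\qquad\Bigl|\sum_{\mathcal I}g-\mu'(b)|\mathcal I|\Bigr|\le\zeta|\mathcal I|.
\end{equation}
\end{lemma}
\begin{proof}
Fix $\eta>0$ and choose $\cV$ with $\dim\cV\le\mu(1)+\eta$. Write $\mathbb E$ for the mean over the levels $[0,n)$, and set $F(T)=\mathbb E\,a^T/(1+a^T)$. If $T$ divides $T'\le\sqrt n$, then, up to an infinitesimal,
\[ F(T')-F(T)=\mathbb E\frac{(a^T-a^{T'})^2}{(1+a^T)(1+a^{T'})^2}\gtrsim\mathbb E(\psi^T-\psi^{T'})^2. \]
So $\st F(j!)$ increases to a limit. By overspill, this limit equals $\st F(T_\infty)$ for some infinite factorial $T_\infty\le\sqrt n$. Let $g$ be $\psi^{T_\infty}$ rounded to multiples of $1/T_\infty$. There are only $2^{o(n)}$ possibilities for $g$, and $\mathbb E|\psi^T-g|\le\eta$ for a large standard factorial $T$.

Let $G(b)=\st(n^{-1}\sum_{i<bn}g(i))$. By \eqref{kraft}, every increment of $G$ is at least the corresponding increment of $\mu$. Also $G(1)\le\mu(1)+\eta$, so $\|G'-\mu'\|_{L^1}\le\eta$. The derivative of the Lipschitz function $b\mapsto\st(n^{-1}\sum_{i<bn}|\psi^T-g|)$ has $L^1$ norm at most $\eta$ as well. Outside a set of $b$ of measure $4\eta/\zeta$, both of these derivatives exist and are at most $\zeta/2$, which gives \eqref{profile}. Since $\eta$ is arbitrary, the lemma follows.
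\end{proof}

\section{Transverse lines fill space}

\subsection{Main result}

The proposition below says that lines which meet at large angles, in a spanning set of directions, occupy as much space as their shadings allow.

\begin{proposition}\label{prop:fill}
Let $d\in\{1,2\}$ and $\ell<r\le1$, and let $C$ be $\ell$-adapted. Let $\Lambda\colon\R\to\R^d$ be an affine map with bounded coefficients, definable from $(L,C)$, with velocity $\mathbf v=(v^1,\dots,v^d)$. Put
\[ \pi=(t_r,[\Lambda(t)]_r),\qquad\Lambda_{\ell,r}=([\Lambda(t_\ell)]_r,[\mathbf v]_{r-\ell}). \]
Assume that there are arbitrarily small $\theta_1,\dots,\theta_d>0$ such that
\begin{equation}\label{span}
h\bigl([v^i]_{\theta_i}\mid C,\pi,([v^{i'}]_{\theta_{i'}})_{i'\ne i}\bigr)>0,\qquad1\le i\le d.
\end{equation}
Then $I(\pi;\Lambda_{\ell,r}\mid C)\ge d(r-\ell)$.
\end{proposition}

\subsection{One window of scales}

\begin{lemma}\label{lem:window}
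For every $\gamma>0$ there is $\eta>0$ with the following property. Let $C$ be $\ell$-adapted and $\tau=\tau_{\ell,\e}$. For $0\le i\le d\le 2$, let $u_i,\mathbf v_i\in\R^d$ be bounded, and put $Z=([\mathbf v_i]_\e)_i$. Assume that
\begin{enumerate}[label=\textup{(\alph*)}]
\item the points $u_i+\tau\mathbf v_i$ agree to precision $\e$;
\item $\val\det(\mathbf v_1-\mathbf v_0,\dots,\mathbf v_d-\mathbf v_0)\le\eta\e$;
\item $I(\tau;Z,[u_i]_\e\mid C)\le\eta\e$ for all $i$.
\end{enumerate}
Then $h([u_0]_\e\mid C,Z)\ge(d-\gamma)\e$.
\end{lemma}
\begin{proof}
Let $M$ be the matrix with columns $[\mathbf v_0]_\e-[\mathbf v_i]_\e$. Put $\e'=(1-\eta)\e$ and $z=[M^{-1}u_0]_{\e'}$. By (a) and (b), $M^{-1}u_i=z+\tau e_i$ to precision $\e'$. Fix $i\ge1$, and let
\[ D=(Z,[z_i]_0,(z_{i'})_{i'\ne i}),\qquad a=z_i-[z_i]_0. \]
Then $(Z,[u_0]_\e)$ determines $(D,a)$, and $(Z,[u_i]_\e)$ determines $(D,a+\tau_{\ell,\e'})$. For small $\eta$, (c) and Lemma \ref{lem:full} give $h(z_i\mid C,D)\ge(1-\gamma/4)\e'$. By the chain rule, $h(z\mid C,Z)\ge d(1-\gamma/4)\e'$. Finally, $(Z,[u_0]_\e)$ determines $z$.
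\end{proof}

\subsection{Proof of Proposition \ref{prop:fill}}

Since the shading depends on the line, the digits of $t$ may be correlated with the position. We first find a width of tubes at which this correlation is small.

Fix $\gamma,\theta>0$, and take $\theta_i\le\theta$ satisfying \eqref{span}. Replacing $[v^i]_{\theta_i}$ by $[v^i]_b$ in \eqref{span} gives a continuous non-constant function of $b$. So there are infinitely many $b<\theta_i$ at which it is smaller than at every point to the right. Choose $N+1$ vectors $b^0,\dots,b^N$ of such numbers, strictly increasing in each coordinate.

Let $\e$ be smaller than all the gaps. Put $\ell_j=\ell+j\e$ and $\tau_j=\tau_{\ell_j,\e}$, and let $J$ be maximal with $\ell_J\le r-\theta$. The parameter sets
\[ C_j^k=\Bigl(C,\ t_{\ell_j},\ \bigl([v^i]_{b_i^k},[\Lambda^i(t_{\ell_j})]_{\ell_j+b_i^k}\bigr)_{i}\Bigr) \]
are $\ell_j$-adapted, and each determines those with smaller $j$ or $k$. By \eqref{telescope} in the variable $k$, there is $k<N$ such that
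\begin{equation}\label{lag}
\frac1J\sum_{j<J}I(\tau_j;C_j^{k+1}\mid C_j^k)\le\e/N.
\end{equation}
Write $b=b^k$ and $C_j=C_j^k$.

Let $\Lambda_0=\Lambda$. For $1\le i\le d$, let $\Lambda_i$ be an independent copy of $\Lambda$ over $(C,\pi,[v^i]_{b_i},([v^{i'}]_{\theta_{i'}})_{i'\ne i})$. Subtract from each of these lines the line recorded in $C_j$, and dilate the coordinates by $\delta^{-b_1},\dots,\delta^{-b_d}$. Let $\mathbf v_i$ be the resulting velocity, which does not depend on $j$. Let $\delta^{\ell_j}u_{ij}$ be the resulting position at time $t_{\ell_j}$. Hypothesis (a) of Lemma \ref{lem:window} holds because the lines share $\pi$. By \eqref{copy} and the choice of $b$, the determinant in (b) has valuation $0$.

Given $[\mathbf v_i]_\e$, the set $C_{j+1}$ determines $\tau_j$ and $[u_{ij}]_\e$. Therefore
\begin{equation}\label{split}
I(\tau_j;Z,[u_{ij}]_\e\mid C_j)\le I(\tau_j;[u_{ij}]_\e,[\mathbf v_i]_\e\mid C_j)+I(Z;C_{j+1}\mid C_j,[\mathbf v_i]_\e).
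\end{equation}
By (H1), the first term on the right is independent of $i$. It is controlled by \eqref{lag}, since $C_j^{k+1}$ determines $[u_{0j}]_\e$ and $[\mathbf v_0]_\e$. The second terms sum over $j$ to at most $6\e$. So, for large $N$ and small $\e$, hypothesis (c) holds for all but $\gamma J$ indices $j$.

Given $C$ and $[\mathbf v]_\theta$, the sequence $C_0,[u_{00}]_\e,C_1,[u_{01}]_\e,\dots$ is determined by $\pi$. Moreover $(C_j,\Lambda_{\ell,r})$ determines $[u_{0j}]_\e$. The chain rule and Lemma \ref{lem:window} now give
\[ I(\pi;\Lambda_{\ell,r}\mid C)\ge\sum_{j<J}h([u_{0j}]_\e\mid C_j,[\mathbf v_0]_\e)-O(\theta)\ge(1-\gamma)(d-\gamma)J\e-O(\theta). \]
Let $\gamma,\theta\to0$. \qed

\section{The plank filtration}

\subsection{Choosing the angle}\label{s:angle}

If $\mu(1)=0$, then $p$ determines $L$, so $h(p)=h(L,t)$. Since $K\ge1$, this contradicts the assumed failure of Theorem \ref{thm:main}. So $\mu(1)>0$.

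Consider the parameters determined both by $(p,[V]_b)$ and by $(L,t_\ell)$. Their joint entropies are bounded. Hence some countable set $\cK(\ell,b)$ of them determines all the others. This set is $\ell$-adapted and increases with $\ell$ and $b$. We enlarge it by further such parameters whenever convenient. Put
\[ F_{\theta,\e}(\ell,b)=\e^{-1}I\bigl(\tau_{\ell,\e};\cK(\ell,b+\theta)\mid\cK(\ell,b)\bigr). \]
The quantity $h(t_r\mid\cK(\ell,b))$ is continuous in $r$ and monotone in $\ell$ and $b$. It follows that $F_{\theta,\e}$ is measurable and that $\int F_{\theta,\e}(\ell,b)\,db\le\theta$. By Fatou's lemma along $\e\in2^{-\mathbb N}$, almost every $(\ell,b)$ satisfies
\begin{equation}\label{generic}
\inf_{\theta>0}\ \liminf_{\e\to0}\ \sum_{j<N}F_{\theta,\e}(\ell+j\e,b)=0\qquad\text{for all }N.
\end{equation}

Fix $b$ slightly larger than the last zero of $\mu$, such that
\[ \mu(b)\le\eta_0/2,\qquad\lambda:=\mu'(b)>0, \]
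Lemma \ref{lem:profile} holds at $b$, and \eqref{generic} holds for almost every $\ell$.

Let $S=[L]_b$. Then $h(S\mid p)=\mu(b)$. From now on \emph{all entropies are conditional on $S$, and $L$ denotes the rescaled line $\delta^{-b}(L-S)$}. Put $R=1-b$, so that $p$ is equivalent to $(t,[L(t)]_R)$. Write
\[ L(t)=(x(t),y(t)),\qquad V=(v,w),\qquad\cK_\ell=\cK(\ell,b). \]
In this notation, $h([V]_\theta\mid p)=\lambda\theta+o(\theta)$ as $\theta\to0$.

\subsection{Planks}

Call a unit vector $\xi$ \emph{$c$-normal} if $p$ determines $[\xi]_c$ and $[\xi\cdot V]_c$. Two $c$-normal vectors are parallel to precision $c$, since otherwise $p$ would determine some $[V]_\theta$ with $\theta>0$. By saturation, there is a largest $c_*\le R$ for which a $c_*$-normal vector exists. After interchanging $x$ and $y$ if necessary, we may take it parallel to $(-q,1)$, with $q\in\delta\Z\cap[-1,1]$, and we have
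\begin{equation}\label{vspread}
h([v]_\theta\mid p)>0\qquad\text{for all }\theta>0.
\end{equation}
Indeed, $p$ and $[v]_\theta$ determine $[V]_\theta$ for $\theta\le c_*$. If $c_*=0$, we choose the coordinates so that \eqref{vspread} holds, and take $q=0$. We call $q$ the \emph{tilt}. Define
\[ c(\ell)=\max\{c\le c_*:(L,t_\ell)\text{ determines }[q]_c\}. \]
This function is non-decreasing and right-continuous.

For $c\le c(\ell)$ with $\ell+c\le R$, put $\bar q=[q]_c$ and define the \emph{plank}
\[ P(\ell,c)=\bigl(t_\ell,\ \bar q,\ [x(t_\ell)]_\ell,\ [w-\bar qv]_c,\ [(y-\bar qx)(t_\ell)]_{\ell+c}\bigr). \]
It is determined both by $p$ and by $(L,t_\ell)$. It determines the planks with smaller $\ell$ and $c$, and $h(P(\ell,c')\mid P(\ell,c))\le3(c'-c)$ for $c'\ge c$. If $\bar x,\bar m,\bar y$ are its last three entries, its \emph{chart} is
\[ X(t')=x(t')-\bar x,\qquad Y(t')=\delta^{-c}\bigl((y-\bar qx)(t')-\bar y-\bar m(t'-t_\ell)\bigr). \]
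The line $(X,Y)$ has a bounded velocity $(v,W)$.

By \eqref{vspread} and Proposition \ref{prop:fill} with $d=1$, planks are filled in their long direction:
\begin{equation}\label{inplane}
I\bigl(t_r,[x(t)]_r\,;\,x_{\ell,r}\mid P(\ell,c)\bigr)\ge r-\ell,\qquad\ell\le r\le R,
\end{equation}
where $x_{\ell,r}=([x(t_\ell)]_r,[v]_{r-\ell})$.

Let $\ell_*=\min\{\ell:\ell+c(\ell)\ge R\}$. We redefine $c(\ell_*)=R-\ell_*$, which preserves monotonicity. For $0\le\ell\le\ell_*$, set
\[ P_\ell=P(\ell,c(\ell)),\qquad\Phi(\ell)=I(P_\ell;L)-2\ell-c(\ell). \]

\begin{proposition}\label{prop:monotone}
We have $\Phi(\ell_*)\ge\Phi(0)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition \ref{prop:monotone}]
By \eqref{inplane}, and since $L$ determines $P_0$,
\[ I(p;L)\ge I(P_{\ell_*};L)+R-\ell_*=\Phi(\ell_*)+2R\ge h(P_0)+2R-c(0). \]
The original lines with given $S$ and $P_0$ lie in a product of two translates of one rectangle, with sides comparable to $\delta^b$ and $\delta^{b+c(0)}$. Writing $\kappa_0=\st(n^{-1}\log K)$, we get $h(L\mid P_0)\le\kappa_0+2R-c(0)$. Hence $h(L\mid p)\le\kappa_0$.

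Removing the conditioning on $S$ costs $\mu(b)$. So the unconditional entropies satisfy $h(p)\ge h(L,t)-\kappa_0-\eta_0/2$. Since $p$ ranges over the $\delta$-cubes meeting $\mathcal F$, this contradicts the assumed failure of the theorem.
\end{proof}

By Lemma \ref{lem:jump} below, $\Phi(\ell_*)-\Phi(0)\ge\int_0^{\ell_*}\Phi'$. So Proposition \ref{prop:monotone} follows once we show that $\Phi'\ge0$ almost everywhere. This is the content of Lemma \ref{lem:flat} and Proposition \ref{prop:twist}.

\subsection{Jumps of the tilt}

\begin{lemma}\label{lem:jump}
The function $\Phi(\ell)+4\ell$ is non-decreasing on $[0,\ell_*]$.
\end{lemma}
\begin{proof}
Let $\ell<\ell^+$, and abbreviate $c=c(\ell)$, $c^+=c(\ell^+)$, $P=P_\ell$, $P^+=P_{\ell^+}$. Put $r=\ell+c^+-c$. Since $h(P^+\mid L,P)\le\ell^+-\ell$, it suffices to prove that $h(P^+\mid P)\ge r-\ell^+$. We may assume that $r>\ell^+$.

Let $P^*$ be an independent copy of $P^+$ over $(L,P)$. By \eqref{copy} and the maximality of $c(\ell)$, the tilts $q^+,q^*$ of the two planks satisfy $\val(q^+-q^*)\le c$. The planks record the affine functions $y-q^+x$ and $y-q^*x$, with slopes to precision $c^+$ and values at $t_\ell$ to precision $\ell+c^+$. Subtracting, we see that $(P^+,P^*)$ determines $x_{\ell,r}$. Therefore
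\[ h(P^+\mid P)\ge h(x_{\ell,r}\mid P^*,P)=h(x_{\ell,r}\mid P^+)\ge h(x_{\ell^+,r}\mid P^+)\ge r-\ell^+, \]
by \eqref{inplane}.
\end{proof}

\subsection{Stationary tilt}

\begin{lemma}\label{lem:flat}
For almost every $\ell<\ell_*$ with $c'(\ell)=0$, we have $\Phi'(\ell)\ge0$.
\end{lemma}
\begin{proof}
Assume that $\Phi'(\ell)$ exists and that \eqref{generic} holds. Put $c=c(\ell)$, and let $\Lambda=(X,Y)$ be the line in the chart of $P_\ell$, with velocity $\mathbf v=(v,W)$. Since $c'(\ell)=0$, replacing $P_r$ by $P(r,c)$ changes entropies by $o(r-\ell)$. Thus
\begin{equation}\label{rate}
I(P(r,c);L\mid P_\ell)=(2+\Phi'(\ell))(r-\ell)+o(r-\ell),\qquad r\downarrow\ell.
\end{equation}

\emph{Case 1: for some $\theta>0$, the pair $(p,[V]_\theta)$ determines no $[W]_\sigma$ with $\sigma>0$.} Take any $\theta_1\le\theta$, and then $0<\theta_2<h([v]_{\theta_1}\mid p)$. Since $p$ determines $P(r,c)$, condition \eqref{span} holds with $C=P_\ell$ and $d=2$. By Proposition \ref{prop:fill}, the left side of \eqref{rate} is at least $2(r-\ell)$.

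\emph{Case 2: for every $\theta>0$, the pair $(p,[V]_\theta)$ determines some $[W]_\sigma$ with $\sigma>0$.} Fix $\gamma>0$, let $\eta$ be given by Lemma \ref{lem:window}, and let $N\ge12/\eta$. By \eqref{generic}, there are $\theta>0$ and arbitrarily small $\e$ such that $F_{\theta,\e}(\ell_j,b)\le\eta/2$ for all $j<N$, where $\ell_j=\ell+j\e$. Put $C_j=\cK_{\ell_j}$, taking these sets nested. By \eqref{telescope}, we may fix $j<N$ with
\[ I([\mathbf v]_\e;C_{j+1}\mid C_j)\le2\e/N. \]
Let $\tau=\tau_{\ell_j,\e}$. Let $\Lambda_0=\Lambda$, and let $\Lambda_1,\Lambda_2,\Lambda_3$ be successive independent copies over $C_{j+1}$, with velocities $\mathbf v_i$. Put
\[ u_i=\delta^{-\ell_j}\bigl(\Lambda_i(t_{\ell_j})-[\Lambda(t_{\ell_j})]_{\ell_j}\bigr). \]
We verify the hypotheses of Lemma \ref{lem:window} for one of the triples $(0,1,2)$ and $(0,1,3)$. Hypothesis (a) holds because the four lines share $P(\ell_{j+1},c)$.

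By \eqref{copy} and \eqref{vspread}, the differences of the first coordinates of the $\mathbf v_i$ have valuation $0$. Suppose that (b) fails for both triples. Then the line through $\mathbf v_0,\mathbf v_1$ agrees with the line through $\mathbf v_2,\mathbf v_3$ to precision $\eta\e$. The two pairs are independent over $C_{j+1}$, so $C_{j+1}$ determines this line to that precision. Undoing the chart, we obtain a $(c+\eta\e)$-normal vector which is determined, to precision $c+\eta\e$, by $(L,t_{\ell_{j+1}})$. Hence $c(\ell_{j+1})\ge c+\eta\e$, which is false for small $\e$. So (b) holds for one of the triples.

For small $\e$, the assumption of Case 2 shows that $\cK(\ell_j,b+\theta)$ determines $[u_0]_\e$ and $[\mathbf v_0]_\e$. So the first term on the right of \eqref{split} is at most $\eta\e/2$, for each $i$. The second is at most $I(Z;C_{j+1}\mid C_j)$. This is at most $6\e/N$, because the velocities are independent over $C_{j+1}$. This proves (c).

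Given $P(\ell_j,c)$ and $[\mathbf v]_\e$, both $L$ and $P(\ell_{j+1},c)$ determine $[u_0]_\e$. Lemma \ref{lem:window} therefore gives
\[ I(P(\ell_{j+1},c);L\mid P(\ell_j,c))\ge h([u_0]_\e\mid P(\ell_j,c),[\mathbf v]_\e)\ge(2-\gamma)\e. \]
Letting $\e\to0$ in \eqref{rate}, we conclude that $\Phi'(\ell)\ge-\gamma$.
\end{proof}

\section{Twisting planks}\label{s:twist}

\subsection{Main result and initial setup}

\begin{proposition}\label{prop:twist}
For almost every $\ell<\ell_*$ with $c'(\ell)>0$, we have $\Phi'(\ell)\ge0$.
\end{proposition}

The function $\ell\mapsto h([v]_\rho\mid P_\ell)$ is non-increasing, with values in $[0,\rho]$. Hence $\int I([v]_\rho;P_{\ell+H\rho}\mid P_\ell)\,d\ell\le H\rho^2$. By Fatou's lemma, almost every $\ell$ satisfies
\begin{equation}\label{fatou}
\liminf_{\rho\to0}\rho^{-1}I([v]_\rho;P_{\ell+H\rho}\mid P_\ell)=0\qquad\text{for all }H\in\mathbb N.
\end{equation}
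Fix such an $\ell>0$ with $\alpha=c'(\ell)\in(0,\infty)$. Assume for a contradiction that
\begin{equation}\label{counter}
\Phi'(\ell)\le-3\gamma(1+\alpha)\qquad\text{for some }\gamma\in(0,\tfrac14).
\end{equation}
Write $P=P_\ell$ and $c=c(\ell)>0$.

We choose the remaining constants in the following order.
\begin{enumerate}[label=(\arabic*)]
\item $K_1$ is given by Lemma \ref{lem:align} below, with $\kappa=\gamma\lambda/10$.
\item $\zeta$ is a small absolute multiple of $\gamma\lambda$, and $\cV,T,g,T_\infty$ are given by Lemma \ref{lem:profile}.
\item $T'\ge(T+K_1)/\zeta$ and $\e_0$ are given by Theorem \ref{thm:inverse}.
\item $N$ is large, then $\rho$ is small, and $\e=\rho/N$.
\end{enumerate}
Fix an integer $H>1+1/\alpha$, and put $\widehat P=P_{\ell+H\rho}$. Then $\widehat P$ determines $P(\ell+\rho,c+\rho)$. By \eqref{fatou}, we may also require of $\rho$ that
\begin{equation}\label{vindep}
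I([v]_\rho;\widehat P\mid P)\le\e.
\end{equation}
Let $m=\e n+O(1)$ be a multiple of $T'$. We read $\delta^{j\e}$ as $2^{-jm}$.

Translate time by $t_\ell$, and dilate the chart of $P$ by $\delta^{-\ell}$ in all three variables. Let $\Lambda$ be the image of $L$. It has bounded coefficients and velocity $(v,W)$. Put $\Lambda_j=[\Lambda]_{j\e}$. For $j<N$, the \emph{$j$th window} is the line
\[ (X_j,Y_j)=\delta^{-j\e}(\Lambda_{j+1}-\Lambda_j), \]
whose velocity we denote by $(\omega_j,W_j)$. The time and the tilt in these coordinates, to precision $\e$, are
\[ s=\tau_{\ell,\e},\qquad\vartheta=\delta^{-c}([q]_{c+\e}-[q]_c). \]
The \emph{height} of the $j$th window is $G_j=[Y_j(s)-\vartheta X_j(s)]_\e$.

\subsection{The heights are sparse}

\begin{lemma}\label{lem:sparse}
We have $\sum_{j<N}h(G_j\mid P,\Lambda_j,s,\vartheta)<(1-2\gamma)\rho$.
\end{lemma}
\begin{proof}
Choose $\ell_j=\ell+j\e/(1+\alpha)+o(\rho)$ with $\ell_j+c(\ell_j)\ge\ell+c+j\e$, and put $P^j=P_{\ell_j}$. There is $j_0=j_0(\alpha)$ such that the following hold for $j\ge j_0$.
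\begin{itemize}
\item $P^j$ determines $(s,\vartheta)$, since $\ell_j\ge\ell+\e$ and $c(\ell_j)\ge c+\e$.
\item $(P^j,\Lambda_j)$ determines $x_{\ell_j,\ell_{j+1}}$, since $\ell_{j+1}\le\ell+j\e$.
\item $(P^{j+1},\Lambda_j)$ determines $G_j$. Indeed, $P^{j+1}$ records the height of $\Lambda$ to precision $(j+1)\e$, at a time and tilt equal to $(s,\vartheta)$ to precision $\e$. Subtract the height of $\Lambda_j$ at that time and tilt.
\end{itemize}
Let $E_j=I(P^j;\Lambda_j\mid P,s,\vartheta)$. By the chain rule and \eqref{inplane},
\begin{align*}
E_{j+1}-E_j&=I(P^{j+1};\Lambda_j\mid P^j)+I(P^{j+1};\Lambda_{j+1}\mid P,\Lambda_j,s,\vartheta)\\
&\ge\ell_{j+1}-\ell_j+h(G_j\mid P,\Lambda_j,s,\vartheta).
\end{align*}
On the other hand, \eqref{counter} gives
\[ E_N\le I(P^N;L\mid P)\le\ell_N-\ell+(1-3\gamma)\rho+o(\rho). \]
Sum over $j\ge j_0$. The omitted indices cost $O(j_0\rho/N)$.
\end{proof}

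Choose $(P,\Lambda_j,s,\vartheta)$-definable sets $A_j\ni G_j$ with $\sum_j\dim A_j<(1-2\gamma)\rho$. Put $T_1=\lfloor\sqrt{T_\infty}\rfloor$. Let $f_j\colon[0,m)\to[0,1]$ be the $T_1$-profile of $G_j$ in $A_j$, rounded to multiples of $1/T_1$. The $f_j$ have zero entropy, and we adjoin them as parameters. Shrink $A_j$ to the points whose rounded profile is $f_j$. By \eqref{kraft},
\begin{equation}\label{thin}
\text{the branching of $A_j$ over each $T_1$-block $\mathcal I$ is at most }2^{\sum_{\mathcal I}f_j+O(1)}.
\end{equation}
Moreover,
\begin{equation}\label{deficit}
\sum_{j<N}\sum_{i<m}(1-f_j(i))\ge2\gamma Nm.
\end{equation}

\subsection{Twists of almost every size}

\begin{lemma}\label{lem:align}
For $\beta,\kappa\in(0,\frac12)$ there is $K_1$ such that the following holds for large $M$. Let $\mathcal G$ contain all but $\kappa M/8$ of the integers in $[0,M]$. For $j\in\mathcal G$, let $\beta2^{-j}\le|a_j|\le2^{-j}$, and let $z_j\in\R$, not all zero. For $i\le j$ in $\mathcal G$, put
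\[ Q_{ij}=a_iz_j+a_jz_i-a_jz_j. \]
Then there is an integer $k_0$, with $2^{-M-K_1}\le2^{-k_0}/\max|z_j|\le2^{K_1}$, such that for all but $\kappa M$ integers $k\in[k_0,k_0+M]$ some $Q_{ij}$ satisfies $2^{-k-K_1}\le|Q_{ij}|\le2^{-k+K_1}$.
\end{lemma}
\begin{proof}
Implicit constants here depend on $\beta,\kappa$. Put $\sigma_j=z_j/a_j$, so that
\[ Q_{ij}=a_ia_j\bigl(\sigma_i+\sigma_j(1-a_j/a_i)\bigr). \]
By homogeneity we may assume that $\max|\sigma_j|=1$. There is an integer $1\le r\le9/\kappa$ such that at most $\kappa M/8$ indices satisfy $8^{-r-1}<|\sigma_j|\le8^{-r}$. Call these indices, and those outside $\mathcal G$, bad. Let $\mathcal S=\{j:|\sigma_j|>8^{-r}\}$ and $k_0=\min\mathcal S$. Then $|z_{k_0}|\sim2^{-k_0}$ and $\max|z_j|\le1$, which gives the bounds on $k_0$.

Fix a large constant $D$. Given $k\in[k_0,k_0+M]$, let $i\in\mathcal S$ be nearest to $k/2$. If $|i-k/2|\le D$, then $|Q_{ii}|=a_i^2|\sigma_i|\sim2^{-k}$.

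Otherwise put $j=k-i$, which lies in $[0,M]$. If $j\in\mathcal S$, then $k/2$ is the midpoint of a gap of $\mathcal S$ longer than $2D$. This happens for at most $M/D$ values of $k$. No point of $\mathcal S$ lies strictly between $i$ and $j$, so each $j$ arises from at most two values of $k$. Hence $j$ is bad for at most $\kappa M/2$ values of $k$. For the remaining $k$ we have $|\sigma_j|\le|\sigma_i|/8$ and $|i-j|>2D$. The pair $\{i,j\}$ then gives $|Q|\sim|a_ia_j\sigma_i|\sim2^{-k}$.
\end{proof}

Consider the type of $(t,q)$ over $(L,P)$ and the $f_j$. By Lemma \ref{lem:local}(i) and saturation, there is an internal set of realizations of this type, containing $(t,q)$, in whose set of times $t$ has $o(n)$ singular scales below $\delta^\ell$. Let $M=\lfloor\gamma m/4\rfloor$. For each non-singular scale $2^{-j}\delta^\ell$ with $j\le M$, choose a realization $(t^*,q^*)$ such that
\[ (a_j,z_j)=\bigl(\delta^{-\ell}(t^*-t),\ \delta^{-c}(q^*-q)\bigr) \]
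satisfies $\beta2^{-j}\le|a_j|\le2^{-j}$. Note that $|z_j|\le1$.

An independent copy of $(t,q)$ has $\val(q^*-q)=c$, by \eqref{copy} and the maximality of $c(\ell)$. It also has $\val(t^*-t)=\ell$, since otherwise $(L,t_\ell)$ would determine $t_{\ell+\theta}$ for some $\theta>0$, contrary to $c'(\ell)>0$. We use this copy as the chosen point at its level. Then $\max|z_j|=\delta^{o(1)}$, and Lemma \ref{lem:align} applies with $-o(n)\le k_0\le M+o(n)$. We discard the $o(n)$ negative values of $k$.

Let $g_j(i)=g(\lfloor bn\rfloor+jm+i)$, and define
\[ \Sigma_j(k)=\sum_{k\le i<m}(1-f_j(i))\,g_j(i-k)\in[0,2m]. \]
For $i\ge k_0+M$, the mean of $g_j(i-k)$ over $k\in[k_0,k_0+M]$ is at least $\lambda/2$, by \eqref{profile}. Since $k_0+M\le\gamma m$, it follows from \eqref{deficit} that the mean of $\sum_j\Sigma_j(k)$ is at least $\gamma\lambda Nm/2$. Hence $\sum_j\Sigma_j(k)\ge\gamma\lambda Nm/4$ for a fraction at least $\gamma\lambda/8>\kappa$ of these $k$. Fix one of them which is not exceptional in Lemma \ref{lem:align}. Then $0\le k\le m/2$, and
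\begin{equation}\label{correlate}
\Sigma_j(k)\ge\gamma\lambda m/8\qquad\text{for at least $\gamma\lambda N/16$ indices }j.
\end{equation}

The lemma supplies two realizations, possibly equal. Let $(s_2,\vartheta_2)$ and $(s_1,\vartheta_1)$ be their times and tilts in the chart, to precision $\e$, the former belonging to the smaller index. Put $(s_0,\vartheta_0)=(s,\vartheta)$, and
\[ \kappa_i=(s_2-s_i)(\vartheta_i-\vartheta_2),\qquad Q=\kappa_1-\kappa_0. \]
Expanding shows that $Q$ equals the quantity in Lemma \ref{lem:align} up to $O(2^{-m})$. Thus
\begin{equation}\label{Qsize}
2^{-k-K_1-1}\le|Q|\le2^{-k+K_1+1}.
\end{equation}

\subsection{The heights are almost invariant}

Let $Z=(s_i,\vartheta_i)_{i=0}^2$, so that $h(Z)\le6\e$. Put $C_j=(P,\Lambda_j,Z)$. For $i\in\{0,1,2\}$, let $G_j^i$ be the truncation to precision $\e$ of
\begin{equation}\label{holonomy}
Y_j(s_2)-\vartheta_2X_j(s_2)-\kappa_i\omega_j=Y_j(s_i)-\vartheta_2X_j(s_i)+(s_2-s_i)(W_j-\vartheta_i\omega_j).
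\end{equation}
Since $\kappa_2=0$, the number $G^2_j$ is the height for realization $2$. By equality of types, it lies in a $C_j$-definable set $A_j^2$ satisfying \eqref{thin}.

Let $\widehat P_i$ be the plank $\widehat P$ for realization $i$. To precision $\rho$, it records a point of $\Lambda$ and a plane containing $\Lambda$. Their time and tilt equal $(s_i,\vartheta_i)$ to precision $\e$. This has two consequences. First, by the right side of \eqref{holonomy}, $(C_j,\widehat P_i)$ determines $G^i_j$. Second, $(\widehat P_i,Z,[v]_{j\e})$ determines $C_j$. Therefore
\[ I(\omega_j;G_j^i\mid C_j)\le h(\omega_j\mid P,[v]_{j\e})-h(\omega_j\mid\widehat P_i,Z,[v]_{j\e}). \]
By \eqref{vindep} and (H1), the right sides sum to
\[ h([v]_\rho\mid P)-h([v]_\rho\mid\widehat P_i,Z)\le7\e. \]
Likewise, $\sum_jI(\omega_j;C_j\mid p,[v]_{j\e})\le h(Z)\le6\e$.

Put $\chi=\e/\sqrt N$. Since $N$ is large, some index $j$ satisfies both \eqref{correlate} and
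\begin{equation}\label{tight}
I(\omega_j;G^0_j\mid C_j),\quad I(\omega_j;G^1_j\mid C_j),\quad I(\omega_j;C_j\mid p,[v]_{j\e})\ \le\ \chi.
\end{equation}
Fix this $j$, and write $\omega=\omega_j$, $G^i=G^i_j$ and $z=-[Q\omega]_\e$. Then $G^1=G^0+z$ to precision $\e$.

\subsection{Finding a contradiction to the inverse theorem}

We enlarge $C_j$ twice, so that $G^0$ and $z$ lie in definable sets with known profiles.

First, let $(p^\dagger,V^\dagger)$ be an independent copy of $(p,V)$ over $(C_j,\omega)$. The first two bounds in \eqref{tight} remain valid with $(C_j,p^\dagger)$ in place of $C_j$.

Second, let $a^\dagger$ be an independent copy of $a=G^0-G^2$ over $(C_j,p^\dagger,G^0)$. Put $C=(C_j,p^\dagger,a^\dagger)$. Then $G^0\in A_j^2+a^\dagger$. Since $(C_j,\omega)$ determines $a$,
\[ I(a^\dagger;G^0,\omega\mid C_j,p^\dagger)=I(a;G^0\mid C_j,p^\dagger)\le\chi. \]
Consequently $I(z;G^0\mid C)$ and $I(z;G^0+z\mid C)$ are at most $2\chi$.

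By \eqref{Qsize}, $z$ determines the first $m-k$ binary digits of $\omega$, given $C$. Recall that $h([v]_\theta\mid p)=\lambda\theta+o(\theta)$, since $c_*>0$. The third bound in \eqref{tight} and \eqref{profile} thus yield
\begin{equation}\label{lower}
n\,h(z\mid C)\ge\lambda(m-k)-\zeta m\ge\sum_{k\le i<m}g_j(i-k)-2\zeta m.
\end{equation}

Let $\cV^\dagger$ be the set $\cV$ with $p^\dagger$ in place of $p$, in rescaled coordinates. Let $\cV'$ consist of those points of $\cV^\dagger$ which share three properties with $V^\dagger$:
\begin{itemize}
\item they lie in the strip $[w-\bar qv]_c=\bar m$ recorded by $P$;
\item their first coordinate has truncation $[v]_{j\e}$;
\item their $T$-profile satisfies the first bound of \eqref{profile} on the levels of window $j$.
\end{itemize}
This set is definable from $C$ and $g$. Let $\varphi$ send a point of $\cV'$ to the corresponding value of $-[Q\omega]_\e$. Then $z=\varphi(V^\dagger)$.

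By Lemma \ref{lem:energy}, there are definable sets $A\subset A_j^2+a^\dagger$ and $B\subset\varphi(\cV')$, of diameter at most $1/4$ and containing $G^0$ and $z$, such that
\[ \|m_A*m_B\|_2\ge\delta^{4\chi}\|m_A\|_2\ge2^{-\e_0m}\|m_A\|_2. \]
Let $A_0,B_0$ be given by Theorem \ref{thm:inverse}. Let $\cJ$ be the union of the $T'$-blocks with $N_i\ge2^{(1-\zeta)T'}$.

The set $A_0$ is uniform and lies in a translate of $A_j^2$. So \eqref{thin} gives
\[ (1-\zeta)|\cJ\cap\mathcal I|\le\sum_{\mathcal I}f_j+O(T') \]
for every $T_1$-block $\mathcal I$. Both $T_1$ and $T_\infty/T_1$ are infinite. Hence $i\mapsto g_j(i-k)$ is constant on all but an infinitesimal fraction of these blocks, and
\begin{equation}\label{Jbound}
\sum_{i\in\cJ,\ i\ge k}g_j(i-k)\le\sum_{k\le i<m}f_j(i)g_j(i-k)+O(\zeta m).
\end{equation}

The set $B_0$ has branching $1$ over each $T'$-block outside $\cJ$. The set $\cV'$ lies in a strip of slope at most $1$ and width $\delta^c\le\delta^\rho$. By \eqref{Qsize}, $\varphi^{-1}(B_0)$ therefore has branching $2^{O(K_1)}$ over the blocks of window $j$ obtained by shifting these blocks back by $k$. Each cube at depth $m-k$ in the window accounts for $2^{O(K_1)}$ points of $B_0$. The variant of \eqref{kraft} in \S\ref{s:profiles}, and our choice of $T$ and $T'$, now give
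\[ \log|B_0|\le\sum_{i\in\cJ,\ i\ge k}g_j(i-k)+O(\zeta m). \]
On the other hand, $\log|B_0|\ge n\,h(z\mid C)-\zeta m-o(n)$. Combining these bounds with \eqref{lower} and \eqref{Jbound}, we find that
\[ \Sigma_j(k)=O(\zeta m), \]
with an absolute implicit constant. This contradicts \eqref{correlate}, by the choice of $\zeta$. Proposition \ref{prop:twist} is proved, and with it Proposition \ref{prop:monotone} and Theorem \ref{thm:main}. \qed

\section{Hausdorff dimension}

\begin{proof}[Proof of Theorem \ref{thm:hausdorff}]
Each measure already gives $\hdim E\ge s$, so we may fix $0<\sigma<\hdim\Omega$. By \cite[Proposition 6.2 and Lemma 2.12]{OS}, the restriction of a uniformly perfect measure on $\R$ to a small interval centered on its support is $(\delta,\beta,C)$-spread-out for all small $\delta$, with $\beta,C$ independent of $\delta$.

We use countable stability of Hausdorff dimension to make the constants uniform. After applying a similarity and shrinking $\Omega$, we may assume the following. The set $\Omega$ has positive $\sigma$-dimensional Hausdorff content. The lines $L_e$ have coefficients in $[-1,1]$. There are probability measures $\nu_e$ on $[0,1)$, all $s$-Frostman and spread-out with the same constants, such that $(t,L_e(t))\in E$ for $t\in\spt\nu_e$.

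Cover $E$ by very small dyadic cubes. For each $e$ there is $n$ such that the cubes of side $\delta=2^{-n}$ cover a part of $L_e$ of $\nu_e$-measure at least $n^{-2}$. For some $n$, the directions with this property have content $\gtrsim n^{-2}$. Among them we find $\gtrsim n^{-2}\delta^{-\sigma}$ lines with $10\delta$-separated velocities. After rounding their coefficients to $\delta\Z$, they form an $O(1)$-Wolff set $\LL$.

By \cite[Lemma 2.11]{OS}, the covered part of each line yields a $(\delta,\beta/4,n^{O(1)})$-spread-out shading with at least $n^{-O(1)}\delta^{-s}$ points. The associated set $\mathcal F$ lies within $O(\delta)$ of the $\delta$-cubes of the cover. By Theorem \ref{thm:main}, there are at least $\delta^{2\eta_0-\sigma-s}$ such cubes. Hence $\hdim E\ge\sigma+s-2\eta_0$. Let $\eta_0\to0$ and $\sigma\to\hdim\Omega$.
\end{proof}

\end{document}
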